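\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dd}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Sy}{\mathsf{S}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Two dimensional links in definite manifolds are null homotopic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Disjointly embedded null homotopic $2$--spheres in an oriented $4$--manifold can be separated by a link homotopy whenever the universal cover has definite intersection form. The embeddings may be wild. For closed simply connected manifolds, definiteness is also necessary. One additional sphere with arbitrary singularities can be allowed if and only if the second homotopy group of the manifold vanishes.
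\end{abstract}

\maketitle

\section{Introduction}

Milnor's notion of \emph{link homotopy} \cite{M} lets each component of a link pass through itself while distinct components stay apart. For $2$--spheres in $4$--space, linking in this sense depends on the presence of singularities. Fenn and Rolfsen \cite{FR} found an essential pair of immersed spheres, whereas Bartels and Teichner \cite{BT} proved that every smoothly embedded link of $2$--spheres in $\R^4$ is link homotopic to the unlink. Their proof does surgery on the link, which requires tubular neighborhoods, and it ends by recognizing a certain manifold as the $5$--ball. We show that smoothness is not needed, and that $\R^4$ can be replaced by any manifold in which no linking arises from the intersection form.

Throughout, $N$ is a connected oriented topological $4$--manifold without boundary, not necessarily compact. A \emph{link map} is a continuous map $S^2\amalg\dots\amalg S^2\to N$ whose components have disjoint images. It is \emph{trivial} if it is link homotopic to a map which is constant on each sphere, or equivalently to the unlink in a ball. A \emph{link} is an injective link map; it need not be locally flat. We call the universal cover $\wt N$ \emph{definite} if $a\cdot a>0$ for all nonzero $a\in H_2(\wt N)$, or if $a\cdot a<0$ for all such $a$. This includes the case $\pi_2N=0$.

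\begin{thm}\label{main}
If $\wt N$ is definite, then every link in $N$ with null homotopic components is trivial.
\end{thm}

There is no condition on $\pi_1N$. The theorem applies to $\R^4$, $S^4$, $S^1\times S^3$, $\mathbb{CP}^2$, all oriented aspherical $4$--manifolds, and connected sums of these.

The smooth theorem of \cite{BT} has been extended to $S^m\amalg\dots\amalg S^m\subset S^{m+2}$ for all $m\ge2$ by Bartels \cite{Ba} together with Borodzik, Powell and Teichner \cite{BPT}. Ionin, Ivanov, Kuzminskiy and Mikhailov \cite{IIKM} recently showed that smooth $2$--links in $S^4$ are even slice. For wild spheres, the closest result we know is that of Schneiderman and Teichner \cite{ST}: a \emph{two} component link map in $S^4$ is trivial if one component is a topological embedding. In other ambient manifolds new phenomena occur. Miller and Stees \cite{MS} used nilpotent quotients of link groups to find infinitely many concordance classes of links with null homotopic components in $S^2\times S^2$. For link homotopy, our hypothesis is sharp in the following sense.

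\begin{thm}\label{sharp}
Let $N$ be closed and simply connected. All links in $N$ with null homotopic components are trivial if and only if the intersection form of $N$ is definite. If it is indefinite, there is a locally flat counterexample with two components.
\end{thm}

Bartels and Teichner conjectured that their theorem survives if one component is not embedded. We determine the oriented manifolds in which this statement holds, again allowing wild embeddings. Their conjecture is the smooth case with $N=\R^4$.

\begin{thm}\label{extra}
The following are equivalent.
\begin{itemize}
\item[(i)] $\pi_2N=0$.
\item[(ii)] Every link map in $N$ whose components are null homotopic, and are injective with at most one exception, is trivial.
\end{itemize}
\end{thm}

We now outline the proof. It removes one component $f$ at a time from the rest $L$ of the link, and it takes place inside $N\times[0,1]$, so that no manifold has to be recognized. There are three steps.
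\begin{itemize}
\item A Chern--Simons argument shows that, if $\wt N$ is definite, the group of the lifted link $\wt L$ has the nilpotent quotients of a free group. It follows that $f$ vanishes in homology with the corresponding nilpotent coefficients (Section~\ref{sec:wild}).
\item A Pontryagin--Thom construction turns $L$ and $f$ into a map from $N$ to a tower of model spaces. The only obstruction to deforming $f$ away is its self-intersection number, which vanishes (Sections~\ref{sec:towers} and~\ref{sec:remove}).
\item Transversality then yields disjoint $3$--manifolds whose loops die in the appropriate Milnor groups. After finger moves these loops bound disks, which are disjoint in dimension five, and the Hurewicz theorem provides a link concordance (Sections~\ref{sec:milnor} and~\ref{sec:remove}).
\end{itemize}
Section~\ref{sec:essential} contains the counterexamples.

Several ideas are borrowed. The use of finger moves, of the Bousfield--Kan theorem on free nilpotent groups, and of the passage from link concordance to link homotopy follows \cite{BT}. Our model spaces are built on those of Orr \cite{O}, and Lemma~\ref{compress} is a relative form of the eventual Hurewicz theorem used by Cochran \cite{C}. The self-intersection number of $f$ is a version of Kirk's invariant \cite{K}. Lemma~\ref{free} uses Chen's power series connections \cite{Ch}, and imitates the standard proof that anti-self-dual connections of charge zero are flat.

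\section{Milnor groups and singular slice disks}\label{sec:milnor}

We write $\gamma_1G=G$ and $\gamma_{k+1}G=[G,\gamma_kG]$. Let $W$ be a connected smooth $5$--manifold. Let $V_1,\dots,V_r$ be compact connected oriented $3$--manifolds, mapped generically to $W$ with disjoint images and with boundary going to boundary. We use the same letters for the images. A generic map is an embedding away from a $1$--dimensional subset of $V_i$. Hence $V_i$ has a meridian $m_i\in\cG=\pi_1(W-\bigcup V_i)$, unique up to conjugation and inversion, and the meridians normally generate $\cK=\ker(\cG\to\pi_1W)$.

The \emph{Milnor subgroup} $\cM\subset\cG$ is normally generated by the commutators $[m_i,m_i^g]$ with $g\in\cG$. The group $\cK/\cM$ is a product of $r$ abelian normal subgroups, so Fitting's theorem gives
\begin{equation}\label{fitting}
\gamma_{r+1}\cK\subset\cM ,
\end{equation}
compare \cite[Lemma 1]{BT}. Filling in one of the $V_i$ maps $\cM$ into the Milnor subgroup of the remaining ones.

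\begin{lem}\label{caps}
Suppose that for each $j$ the image of $\pi_1V_j$ lies in the Milnor subgroup of $\pi_1(W-\bigcup_{i\ne j}V_i)$. Then, after finger moves in the interior of $W$, the maps $V_j\to W$ extend to maps $V_j^+\to W$ with disjoint images, where $V_j^+$ is a simply connected complex obtained from $V_j$ by attaching $2$--cells. These cells map to the interior of $W$.
\end{lem}

\begin{proof}
Choose finitely many loops generating each $\pi_1V_j$. In the complement of the other components, each loop is homotopic to a product of conjugates of commutators $[m_i,m_i^g]^{\pm1}$ with $i\ne j$. For each commutator that occurs, do a finger move from $V_i$ to itself along an arc determined by $g$. By general position the arcs are disjoint, and they miss the chosen homotopies and the other components. After the move, the commutator is the attaching map of the top cell of a Clifford torus in the complement of $V_i$. Thus the loops in $V_j$ now bound disks in $W-\bigcup_{i\ne j}V_i$. Since $2+2<5$, the disks belonging to different $j$ can be made disjoint.
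\end{proof}

We shall use the main theorem of \cite{BPT} in the following case. If $Y$ is a compact smooth $4$--manifold, then two immersed link maps of a closed surface into $Y$ which are joined by an immersed link concordance in $Y\times[0,1]$ are link homotopic. For closed $Y$ this is contained in \cite[Theorem 5]{BT}.

\begin{lem}\label{slice}
Let $N$ be smooth. A link map in $N\times 0$ whose components extend to maps $D^3\to N\times[0,1]$ with disjoint images is trivial.
\end{lem}

\begin{proof}
Add collars and approximate by generic smooth maps. Puncture each ball and drag the punctures to the top along disjoint arcs. This gives a link concordance to small spheres in disjoint balls. Its finitely many cross caps can be pushed out through the lower boundary, as in the proof of \cite[Theorem 5]{BT}, which changes the lower end by small cusp homotopies. The resulting immersed concordance lies over a compact submanifold $Y\subset N$, and the quoted theorem applies.
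\end{proof}

\section{Wild links in definite manifolds}\label{sec:wild}

In Sections~\ref{sec:wild}--\ref{sec:remove} the manifold $N$ is smooth, $\pi=\pi_1N$, and $L=L_1\cup\dots\cup L_n$ is a link, possibly wild, with null homotopic components. We identify the components with their images. Put $X=N-L$, and let $\wt X$ and $\wt L$ be the preimages of $X$ and $L$ in $\wt N$. The group $\pi$ acts freely on the set $P$ of components of $\wt L$.

By excision and duality, $H_q(\wt N,\wt X)\cong\bigoplus_P H^{4-q}(S^2)$. The map $H_2(\wt N)\to H_2(\wt N,\wt X)$ records intersection numbers with the components of $\wt L$, so it is zero. Hence $\wt X$ is connected and
\begin{equation}\label{homology}
H_1(\wt X)\cong\Z[P],\qquad H_2(\wt X)\cong H_2(\wt N).
\end{equation}
By a \emph{meridian} we mean any loop in $\wt X$ which represents one of these basis elements, or the projection of such a loop to $X$. We set
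\[
G=\pi_1X,\qquad K=\pi_1\wt X=\ker(G\to\pi),\qquad \Gamma_k=G/\gamma_kK,\qquad Q_k=K/\gamma_kK .
\]

The only local property of a wild sphere that we need comes from its being a simply connected ANR. Every neighborhood $O$ of $L_j$ contains a smaller neighborhood which retracts onto $L_j$ and whose loops are null homotopic in $O$. In particular, a closed $1$--form defined near $L_j$ is exact near $L_j$. The next lemma says that nilpotent quotients do not see wildness.

\begin{lem}\label{local}
For each $k\ge2$, the sphere $L_j$ has arbitrarily small connected open neighborhoods $O_j$ such that the image of $\pi_1(O_j-L_j)$ in $\Gamma_k$ is generated by a loop $m_j$ which represents the boundary of a generator of $H_2(O_j,O_j-L_j)\cong\Z$.
\end{lem}

\begin{proof}
Choose connected open neighborhoods $O^0\supset O^1\supset\dots\supset O^{k-1}$ missing the other components, such that loops in $O^0$ are null homotopic in $N$ and loops in $O^{i+1}$ are null homotopic in $O^i$. The sets $O^i-L_j$ are connected by duality. Choose a loop $m_j$ in $O^{k-1}-L_j$ representing the boundary of the generator, and let $A_i\subset Q_k$ be the image of $\pi_1(O^i-L_j)$.

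A loop in $O^{i+1}-L_j$ is null homologous in $O^i$, so it is homologous in $O^i-L_j$ to a multiple of $m_j$. Thus $A_{i+1}\subset\langle m_j\rangle[A_i,A_i]$. By induction $A_i\subset\langle m_j\rangle\gamma_{i+1}Q_k$, and we take $O_j=O^{k-1}$.
\end{proof}

Let $F$ be the free group on $P$, and map it to $K$ by a choice of meridians. We say that $L$ has \emph{free nilpotent quotients} if $F/\gamma_kF\to Q_k$ is an isomorphism for all $k$. In that case any family representing a basis of $H_1(K)$ freely generates the free nilpotent group $Q_k$, so the choice of meridians is immaterial.

\begin{lem}\label{free}
If $\wt N$ is definite, then $L$ has free nilpotent quotients.
\end{lem}

\begin{proof}
Surjectivity follows from \eqref{homology}, because a nilpotent group is generated by any set which generates its abelianization. An element of the kernel involves only finitely many meridians, and it remains in the kernel when all other components of $\wt L$ are filled in. So it suffices to prove injectivity when $N$ is simply connected and definite and $L$ has finitely many components.

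Call a form on $X$ \emph{bounded} if it vanishes outside a compact subset of $N$. The generator of $H^2(N,N-L_j)\cong H_2(L_j)$ dies in $H^2_c(N)\cong H_2(N)$. Hence there is a bounded closed $1$--form $\alpha_j$ on $N-L_j$ with integral $1$ over the meridian of $L_j$. After subtracting an exact form, $\alpha_j$ vanishes near the other components.

Let $T=\R\langle\langle x_1,\dots,x_n\rangle\rangle$ be the algebra of noncommutative power series. We construct a $T$--valued $1$--form $A=A_1+A_2+\cdots$ on $X$ with $dA+A\wedge A=0$. Here $A_1=\sum\alpha_jx_j$, and for $d\ge2$ the form $A_d$ is bounded, is homogeneous of degree $d$ in the $x_j$, and vanishes near $L$.

Suppose that $A=A_1+\dots+A_{d-1}$ has been found so that $\Omega=dA+A\wedge A$ has no terms of degree less than $d$, where $d\ge 2$. Near $L_j$ we have $A=\alpha_jx_j$, so $\Omega$ has compact support in $X$. By the Bianchi identity its degree $d$ part $\sum_w\omega_w\,w$ is closed, where $w$ runs over the words of length $d$. Let $a_w=[\omega_w]\in H^2_c(N;\R)$. Write $\tr$ for the projection from $T$ to the space of cyclic words. Then
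\[
\tr(\Omega\wedge\Omega)=d\,\tr\bigl(A\wedge dA+\tfrac23A\wedge A\wedge A\bigr).
\]
The $3$--form on the right is bounded and vanishes near $L$. In degree $2d$, Stokes' theorem therefore gives
\[
\sum_{v,w}(a_v\cdot a_w)\tr(vw)=0 .
\]
The cyclic rotations of the word $ww$ are the words $w'w'$, with $w'$ a rotation of $w$. So the coefficient of $\tr(ww)$ is $\sum_{w'}a_{w'}\cdot a_{w'}$. The intersection form on $H^2_c(N;\R)\cong H_2(N)\otimes\R$ is definite, and hence $a_w=0$ for all $w$.

Thus $\sum\omega_w\,w=-dA_d$ for a compactly supported form $A_d$ on $N$. This form is closed near $L$, so we can make it vanish there by subtracting an exact form. This completes the induction.

The holonomy of the flat connection $A$ is a homomorphism $\pi_1X\to T^\times$ which sends the $j$th meridian to $1\pm x_j+(\text{higher terms})$. It maps $\gamma_k\pi_1X$ to elements congruent to $1$ modulo degree $k$. By Magnus' theorem, a word in the meridians with this property lies in $\gamma_kF$.
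\end{proof}

Coefficient modules are left modules, and the bar denotes the involution $g\mapsto g^{-1}$ of a group ring. Poincar\'e duality and the cup product give a pairing
\[
H_2(X;M)\otimes H_2(X;M')\to(M\otimes M')_G
\]
which is natural in $M$ and $M'$. For a group ring $\Lambda$ of a quotient of $G$, we identify $(\Lambda\otimes\Lambda)_G$ with $\Lambda$ by $a\otimes b\mapsto\bar ab$ and obtain the usual intersection form $\lambda$. Let $I=\ker(\Z G\to\Z\pi)$. We use the same letter for the image of this ideal in $\Z\Gamma_k$.

\begin{lem}\label{deep}
Let $\wt N$ be definite and let $f\colon S^2\to X$ be null homotopic in $N$. If $\pi_2N=0$, or if $f$ is injective, then
\begin{equation}\label{null}
[f]=0\in H_2(X;\Z G/I^i)\quad\text{for all } i .
\end{equation}
\end{lem}

\begin{proof}
Let $\fk$ be the augmentation ideal of $K$. By Shapiro's lemma the group in question is $H_2(\wt X;\Z K/\fk^i)$, and we replace $f$ by a lift to $\wt X$. By Lemma~\ref{free}, the group $T_i=\fk^i/\fk^{i+1}$ is free abelian on the words of length $i$ in the alphabet $P$. By \eqref{homology} we have $H_2(\wt X;T_i)=H_2(\wt N)\otimes T_i$. If $\pi_2N=0$, all these groups vanish and we are done.

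If $f$ is injective, its image has a neighborhood whose loops are null homotopic in $\wt X$. Hence $\lambda(f,f)=f\cdot f=0$ in $\Z K$. Statement \eqref{null} holds for $i=1$ by \eqref{homology}. If it holds for $i$, then $[f]$ comes from $H_2(\wt X;\fk^i)$. Let $\sum a_w\otimes w$ be the image of such a preimage in $H_2(\wt N)\otimes T_i$. By naturality of the pairing,
\[
0=\lambda(f,f)\equiv\sum_{v,w}(a_v\cdot a_w)\,\bar v\,w \pmod{\fk^{2i+1}} .
\]
In $T_i$, the element $\bar v$ is $(-1)^i$ times the reversed word. The products $\bar vw$ are therefore linearly independent in $T_{2i}$. Thus $a_w\cdot a_w=0$, so $a_w=0$ for all $w$, and \eqref{null} holds for $i+1$.
\end{proof}

\section{Towers of nilpotent quotients}\label{sec:towers}

A tower $\cdots\to M_{k+1}\to M_k\to\cdots$ of abelian groups is \emph{pro-zero} if for each $k$ some map $M_l\to M_k$ vanishes. This property passes to subtowers, quotients and extensions. All our towers start at $k=2$.

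\begin{lem}\label{BK}
For a free group $F$ of any rank and for $q\ge2$, the tower $H_q(F/\gamma_kF)$ is pro-zero.
\end{lem}

\begin{proof}
For finite rank this is due to Bousfield and Kan \cite{BK}, see also \cite[Theorem 3]{BT}. By taking direct limits, it suffices to show that $l$ can be chosen independently of the rank.

Let $F$ have a finite basis. Killing a basis element $x$ defines an idempotent endomorphism $p_x$, and these commute. So the tower splits as the direct sum, over subsets $S$ of the basis, of the images of the idempotents $e_S=\prod_{x\in S}(1-p_x)\prod_{x\notin S}p_x$. The summand for $S$ comes from the free group on $S$. The spectral sequences of the lower central series filter $H_q(F/\gamma_kF)$ naturally by subquotients of groups spanned by products of $q$ Lie brackets of length less than $k$. If $|S|>q(k-1)$, then $e_S$ kills all such products, so the idempotent $e_S$ is zero on $H_q(F/\gamma_kF)$. Hence an $l$ which works in rank $q(k-1)$ works in every rank.
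\end{proof}

For the rest of this section assume that $L$ has free nilpotent quotients. Put $\Lambda_k=\Z\Gamma_k$ and $J_k=I^k\subset\Lambda_k$, so that $\Lambda_k/J_k=\Z G/I^k$.

\begin{lem}\label{coeff}
For all $q\geq 0$, the towers $H_q(Q_k;J_k)$ and $H_q(\Gamma_k;J_k)$ are pro-zero.
\end{lem}

\begin{proof}
The map $J_{k+1}\to H_0(Q_k;J_k)=J_k/IJ_k$ is zero. For $q\ge1$ we have $H_q(Q_k;J_k)\cong H_{q+1}(Q_k;\Z G/I^k)$, since $\Lambda_k$ is free over $\Z Q_k$. The map from level $l$ to level $k$ factors through $H_{q+1}(Q_l;\Z G/I^k)$. For fixed $k$, the module $\Z G/I^k$ has a finite filtration whose quotients are free abelian with trivial $K$--action. So these groups form a pro-zero tower in $l$, by Lemma~\ref{BK}. The statement for $\Gamma_k$ follows from the spectral sequence of $Q_k\to\Gamma_k\to\pi$.
\end{proof}

The next lemma is needed only when $\pi$ has $2$--torsion.

\begin{lem}\label{involution}
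Every element $\sigma\in\pi$ of order two lifts to an element of order two in $\Gamma_k$.
\end{lem}

\begin{proof}
Choose $s\in G$ over $\sigma$. Choose elements $x_p\in K$, $p\in P$, which represent the meridians up to sign, with $x_{\sigma p}=sx_ps^{-1}$ for $p$ in a set of representatives of the $\sigma$--orbits. There is a finite $\sigma$--invariant set $P_0\subset P$ such that $s^2$ is congruent modulo $\gamma_kK$ to a word in the $x_p$ with $p\in P_0$. The normal closure in $K$ of the remaining $x_p$ is invariant under $s$. Dividing $\langle K,s\rangle$ by it and by $\gamma_lK$, we obtain a tower of extensions
\[
1\to F_0/\gamma_lF_0\to B_l\to\Z/2\to1 ,
\]
where $F_0$ is free on $P_0$. The subgroup of $\Gamma_k$ generated by $s$ and the $x_p$ with $p\in P_0$ maps isomorphically onto $B_k$. Since $F_0/\gamma_kF_0$ is torsion free, it suffices to show that $B_k$ has torsion.

Consider the spectral sequences of these extensions with $\F_2$ coefficients. The row $q=1$ vanishes outside the zeroth column, because $\F_2[P_0]$ is a free module over $\F_2[\Z/2]$. The rows $q\ge2$ are pro-zero by Lemma~\ref{BK}. Fix $m\ge3$. The generator of $E^2_{m,0}$ is killed by $d_2$. If it survives to $E^r$ for all $l$, where $r\ge3$, then its image under $d_r$ comes from arbitrarily high levels, and so is zero. It follows that $H_m(B_k;\F_2)\ne0$ for all $m\ge3$.

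On the other hand, $B_k$ contains a finitely generated torsion free nilpotent group with index two. If $B_k$ were torsion free, it would have finite cohomological dimension by Serre's theorem \cite[VIII.3.1]{Br}.
\end{proof}

For a free abelian group $J$, let $\Sy(J)\subset J\otimes J$ be the group of symmetric tensors. For an ideal $J$ in a group ring $\Z\Gamma$, the formula $\mu(a\otimes b)=\bar ab$ defines maps from the coinvariants $(J\otimes J)_\Gamma$ and $\Sy(J)_\Gamma$ to $\Z\Gamma$.

\begin{lem}\label{quadratic}
The kernels of $\mu\colon\Sy(J_k)_{\Gamma_k}\to\Lambda_k$ form a pro-zero tower.
\end{lem}

\begin{proof}
We show that the kernel at level $l=3k$ dies at level $k$. The ring $\Lambda_l$ and the ideal $J_l=\bigoplus_{g\in\pi}J_l^g$ are graded by $\pi$. Accordingly, $\Sy(J_l)_{\Gamma_l}$ splits as a direct sum over the unordered pairs $\{g,g^{-1}\}$, and $\mu$ maps the summand for $\{g,g^{-1}\}$ into degrees $g^{\pm1}$. So we can treat one summand at a time. There are two cases.
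\begin{itemize}
\item If $g^2\ne1$, the summand is $(J_l^1\otimes J_l^g)_{Q_l}$. Right multiplication by a lift of $g^{-1}$ identifies it with $(J_l^1\otimes J_l^1)_{Q_l}$. In this case let $C$ be the trivial group.
\item If $g^2=1$, let $C=\langle g\rangle$. The summands for the elements of $C$ make up $\Sy(J_l^C)_{\Gamma_l^C}$, where $\Gamma_l^C$ is the preimage of $C$ and $J_l^C=J_l\cap\Z\Gamma_l^C$.
\end{itemize}

By Lemma~\ref{involution}, $C$ lifts to $\Gamma_l$. Let $F'$ be free on one meridian from each $C$--orbit in $P$, and put $\Pi=C*F'$. Then $F=\ker(\Pi\to C)$ is free on $P$, and $\Gamma_i^C=\Pi/\gamma_iF$ for $i\le l$. Put
\[
\fa=\ker(\Z\Pi\to\Z C),\qquad \fr_i=\ker(\Z\Pi\to\Z[\Pi/\gamma_iF])\subset\fa^i .
\]
The identity $xrx^{-1}r^{-1}-1=\bigl((x-1)(r-1)-(r-1)(x-1)\bigr)x^{-1}r^{-1}$ shows that $\fr_{i+1}\subset\fa\fr_i+\fr_i\fa$. Applying this $2k$ times gives
\begin{equation}\label{ideal}
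\fr_l\subset\fr_k\fa^k+\fa^k\fr_k .
\end{equation}

The ideal $\fa^k$ is a free left $\Z\Pi$--module, with basis the $k$--fold products $w$ of elements $x-1$, where $x$ runs through a basis of $F$. The $\bar w$ form a right basis. Hence the elements $\bar whw'$, $h\in\Pi$, are linearly independent, and $\mu$ is injective on $(\fa^k\otimes\fa^k)_\Pi$. Moreover, $\Sy(\fa^k)$ is the permutation module on unordered pairs of elements $hw$. The map $\Sy(\fa^k)_\Pi\to(\fa^k\otimes\fa^k)_\Pi$ sends distinct orbits to nonzero elements with disjoint supports. So $\mu$ is also injective on $\Sy(\fa^k)_\Pi$.

In the first case, lift an element of the kernel to $\xi\in(\fa^l\otimes\fa^l)_\Pi$. Then $\mu(\xi)\in\fr_l$. By \eqref{ideal} and injectivity, the image of $\xi$ in $(\fa^k\otimes\fa^k)_\Pi$ comes from $\fr_k\otimes\fa^k+\fa^k\otimes\fr_k$. It therefore dies at level $k$.

In the second case, lift to $\xi\in\Sy(\fa^l)_\Pi$. Then $\mu(\xi)\in\fr_l$ is an integral combination of $1$ and elements $h+h^{-1}$. Its augmentation is zero, so $\mu(\xi)=z+\bar z$ for some $z\in\Z\Pi$. In $\Z\Gamma_l^C$ we have $z+\bar z=0$, and the bar permutes a basis of this ring. Hence $z=y-\bar y+x$ with $y\in\Z\Pi$ and $x\in\fr_l$, and $\mu(\xi)=x+\bar x$. Use \eqref{ideal}, and replace the part of $x$ in $\fa^k\fr_k$ by its conjugate. We obtain
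\[
\mu(\xi)=\mu\Bigl(\sum_i r_i\otimes b_i+b_i\otimes r_i\Bigr),\qquad r_i\in\fr_k,\ b_i\in\fa^k .
\]
By injectivity this sum is the image of $\xi$ in $\Sy(\fa^k)_\Pi$, and it dies at level $k$.
\end{proof}

Let $E_k\to B\Gamma_k$ be the fibration with section whose fiber is $K(J_k,2)$, with the given action of $\Gamma_k$ on $J_k$. Using functorial models, we regard $(E_k,B\Gamma_k)$ as a tower of CW pairs. There is a tautological class $\iota\in H^2(E_k,B\Gamma_k;J_k)$. Lifts to $E_k$ of a map $Z\to B\Gamma_k$ which agree with the section on a subcomplex $Z_0$ are classified by the pullback of $\iota$ to $H^2(Z,Z_0;J_k)$. Evaluating $\iota\cup\iota$ and applying $\mu$ defines
\[
\kappa_k\colon H_4(E_k,B\Gamma_k;\Z)\to(J_k\otimes J_k)_{\Gamma_k}\to\Lambda_k .
\]

\begin{lem}\label{model}
The towers $H_q(E_k,B\Gamma_k;\Z\pi)$ for $q\le3$ are pro-zero, and so is the tower $\ker\kappa_k$.
\end{lem}

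\begin{proof}
Since $J_k$ is free abelian, the reduced homology of $K(J_k,2)$ in degrees at most four consists of $J_k$ in degree two and $\Sy(J_k)$ in degree four. The latter identification is given by $\iota\cup\iota$. The Serre spectral sequence shows that $H_q(E_k,B\Gamma_k;\Z\pi)=H_{q-2}(Q_k;J_k)$ for $q\le3$. It also gives an exact sequence
\[
\Sy(J_k)_{\Gamma_k}\to H_4(E_k,B\Gamma_k;\Z)\to H_2(\Gamma_k;J_k),
\]
in which the first map followed by $\kappa_k$ is $\mu$. Now apply Lemmas~\ref{coeff} and~\ref{quadratic}.
\end{proof}

\begin{lem}\label{compress}
Let $(A_k,B_k)$ be a tower of connected CW pairs in which all spaces have fundamental group $\pi$, compatibly with all maps. Suppose that the towers $H_q(A_k,B_k;\Z\pi)$ are pro-zero for $q=2,3$. For each $k$ there is $k'\ge k$, depending only on these two towers, with the following property.

Let $\varphi\colon N\to A_{k'}$ induce the identity on $\pi$ and map the complement of a compact set into $B_{k'}$. If $\varphi_*[N]=0\in H_4(A_{k'},B_{k'};\Z)$, then the composite $N\to A_k$ can be deformed into $B_k$ by a compactly supported homotopy.
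\end{lem}

\begin{proof}
We claim that, for $q=1,2,3$ and every $k$, some structure map into $(A_k,B_k)$ factors up to homotopy through a $q$--connected pair with fundamental group $\pi$. This is clear for $q=1$. Assume it for $q-1$. Compose one such factorization, a structure map which is zero on $H_q$, and a second such factorization. In the middle we obtain a map $(A,B)\to(A',B')$ of $(q-1)$--connected pairs which is zero on $H_q(\,\cdot\,;\Z\pi)$. By the Hurewicz theorem in the universal covers, it is zero on $\pi_q$. Take a model for $(A,B)$ with relative cells of dimension at least $q$, and let $B^+$ be the relative $q$--skeleton. The map can be deformed to take $B^+$ into $B'$. So it factors through the $q$--connected pair $(A,B^+)$, and the claim follows.

Choose $k'$ such that $(A_{k'},B_{k'})\to(A_k,B_k)$ factors through a $3$--connected pair $(A,B)$. The only obstruction to deforming $N\to A$ into $B$ with compact support lies in
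\[
H^4_c(N;\pi_4(A,B))\cong\pi_4(A,B)_\pi\cong H_4(A,B;\Z).
\]
It is the image of $[N]$, which vanishes.
\end{proof}

\section{Removing a component}\label{sec:remove}

Here $\wt N$ need not be definite. We assume that $n\ge1$, that $L$ has free nilpotent quotients, and that $f\colon S^2\to X$ is a generic smooth map satisfying \eqref{null}. Observe first that
\begin{equation}\label{kirk}
\lambda(f,f)=0\in\Lambda_l\quad\text{for all } l .
\end{equation}
Indeed, by \eqref{null} this element lies in every power of $I$. The powers of the augmentation ideal of a finitely generated torsion free nilpotent group intersect in zero \cite{J}. The same then holds for $Q_l$, which is a union of finitely generated retracts, and hence for the ideal $I\subset\Lambda_l$.

Fix $k=n+2$. Let $k'$ be the number which Lemma~\ref{compress} assigns to $k$ and the towers $H_q(E_i,B\Gamma_i;\Z\pi)$, $q=2,3$. By Lemma~\ref{model} we can choose $l\ge k'$ such that $\ker\kappa_l$ dies at level $k'$. Choose $O_j$ and $m_j$ as in Lemma~\ref{local} for the level $l$, with the $O_j$ disjoint from each other and from $f$. After basing the $m_j$, define
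\[
Y_i=B\Gamma_i\cup_{m_1}D^2\cup\dots\cup_{m_n}D^2,\qquad Y_i'=E_i\cup_{B\Gamma_i}Y_i .
\]
The conjugates of the $m_j$ generate $Q_i$, so these spaces have fundamental group $\pi$. The pair $(Y_i',Y_i)$ has the homology of $(E_i,B\Gamma_i)$, and the bundle projection defines a retraction $Y_i'\to Y_i$.

By \eqref{null}, the class $[f]\in H_2(X;\Lambda_l)$ is the image of some $\wt f\in H_2(X;J_l)$. The map $f$, the class $\wt f$ and the homology between them are carried by a compact subset of $X$. Choose compact connected smooth neighborhoods $U_j\subset O_j$ of $L_j$ which miss this subset, which retract onto $L_j$, and whose loops are null homotopic in $O_j$.

Put $W=N\times[0,1]$. Given disjoint framed $3$--manifolds $V_1,\dots,V_n\subset W$, we write $W_0$ for their exterior and $K_W$ for the kernel of $\pi_1W_0\to\pi$. We split $\dd W_0$ into $\dd_-=W_0\cap(N\times0)$ and the remainder $\dd_+$, which consists of the tubes $V_j\times S^1$ and the top.

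\begin{lem}\label{cobordism}
There are closed connected surfaces $\Sigma_j\subset U_j$, homologous to $L_j$ in $U_j$, disjoint compact connected framed $3$--manifolds $V_j\subset W$ with $\dd V_j=\Sigma_j\times\{0,1\}$, and an epimorphism $\rho\colon\pi_1W_0\to\Gamma_k$ over $\pi$, such that:
\begin{itemize}
\item[(i)] $\ker\rho=\gamma_kK_W$, and $\rho$ is trivial on the push-offs of the $V_j$;
\item[(ii)] there is a class $v\in H_3(W_0,\dd_-;J_k)$ whose boundary maps to $[f]\in H_2(\dd_-;\Lambda_k)$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma~\ref{local}, we may assume that the classifying map $X\to B\Gamma_l$ factors on $U_j-L_j$ as a map to $S^1$ followed by $m_j$. The coboundary of the corresponding class in $H^1(U_j-L_j)$ takes the value $1$ on a generator of $H_2(U_j,U_j-L_j)$. It therefore generates $H^2(U_j,U_j-L_j)\cong H_2(L_j)$.

Extend $\dd U_j\to S^1$ to a map $U_j\to D^2$ transverse to $0$, and let $\Sigma_j$ be the preimage of $0$. This surface is dual to the above coboundary, so it is homologous to $L_j$ when suitably oriented. It is nonempty because $U_j$ retracts onto $L_j$. We make it connected by the usual ambient surgeries, along arcs in $U_j-\Sigma_j$ with winding number zero. After a homotopy in $U_j$, we have a map $\psi\colon N\to Y_l$ which projects a tubular neighborhood $\Sigma_j\times D^2$ onto the $j$th $2$--cell, and which sends the exterior $X_\Sigma$ of the surfaces to $B\Gamma_l$.

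The class $\wt f$ is carried by the interior of $X_\Sigma$. Let $u$ be its compactly supported Poincar\'e dual, with coefficients in $J_l$. Use $u$ to lift $\psi|X_\Sigma$ to $E_l$. This gives $\varphi\colon N\to Y_l'$, which retracts to $\psi$ and agrees with $\psi$ outside a compact subset of the interior of $X_\Sigma$. By \eqref{kirk},
\[
\kappa_l(\varphi_*[N])=\mu\langle u\cup u,[X_\Sigma]\rangle=\lambda(f,f)=0 .
\]
Hence $\varphi_*[N]$ vanishes at level $k'$. By Lemma~\ref{compress}, at level $k$ there is a compactly supported homotopy from $\varphi$ to a map into $Y_k$. Applying the retraction $Y_k'\to Y_k$ to this homotopy shows that the latter map is homotopic to $\psi$, again with compact support. So we obtain $\Phi\colon W\to Y_k'$, a compactly supported homotopy from $\varphi$ to $\psi$.

Make $\Phi$ transverse to the centers of the $2$--cells, and let $V_j$ be the preimages. We may assume that $\Phi$ projects $V_j\times D^2$ onto the $j$th cell and maps $W_0$ to $E_k$. Let $\rho$ be the induced homomorphism to $\pi_1E_k=\Gamma_k$. Its image surjects onto $\pi$ and contains a conjugate of each $m_j$. It thus contains representatives of a basis of $H_1(Q_k)$, so $\rho$ is onto. Consequently, any two components of $V_j$ can be joined by an arc in $W_0$ which maps to a null homotopic loop in $E_k$. Homotopies of $\Phi$ near such arcs perform ambient surgeries which make each $V_j$ connected.

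The push-off $V_j\times\{1\}\subset V_j\times S^1$ maps to a point, so $\rho$ is trivial on it. In particular, the lifts of the $V_j$ to $\wt N\times[0,1]$ are indexed by $P$. They are connected, so $K_W$ is normally generated by one meridian for each element of $P$. These meridians generate $K_W/\gamma_kK_W$, and $\rho$ sends them to a free generating family of $Q_k$. Hence $K_W/\gamma_kK_W\cong Q_k$, which proves (i).

Finally, $\Phi$ maps $\dd_+$ and the complement of a compact subset of $W_0$ into $B\Gamma_k$. So $\Phi^*\iota\in H^2_c(W_0,\dd_+;J_k)$, and this class restricts to the image of $u$ on $\dd_-$. Its Poincar\'e dual, with the appropriate sign, is the class $v$ in (ii).
\end{proof}

\begin{lem}\label{vzero}
There is a generic map of a compact connected oriented $3$--manifold $V_0$ to $W_0$, with $\dd V_0=S^2$ mapped by $f\times0$, such that $V_0,V_1,\dots,V_n$ satisfy the hypothesis of Lemma~\ref{caps}.
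\end{lem}

\begin{proof}
The image of $v$ in $H_3(W_0,\dd_-;\Lambda_k)$ is a relative homology class of the connected $\Gamma_k$--cover of $W_0$. It is represented by a map of a compact oriented $3$--manifold. Oriented bordism and homology agree in degree two, so we can add a bordism in the cover of $\dd_-$ and assume that the boundary is a lift of $f$. Connect the components by $1$--handles, project to $W_0$, push the interior off $\dd W_0$, and make the map generic. This is $V_0$.

Loops in $V_0$ lift to the cover, so they lie in $\gamma_kK_W$. By \eqref{fitting} they lie in the Milnor subgroup of $\pi_1W_0$, as required.

It remains to treat the loops in $V_j$ for $j\ge1$. Let $\cG=\pi_1(W_0-V_0)$, with subgroups $\cK$ and $\cM$ as in Section~\ref{sec:milnor}. Let $y$ be a meridian of $V_0$ and let $A$ be its normal closure, so that $\cG/A=\pi_1W_0$. Since there are $n+1=k-1$ components, \eqref{fitting} gives
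\[
[A,A]\cdot\gamma_k\cK\subset\cM .
\]
We show that the push-off $\ell\in\cG$ of any loop in $V_j$ lies in the group on the left. This suffices, as we can then fill in $V_j$.

Put $R=\Lambda_k/I^{k-1}$. The chain $V_0$ is dual to a class in $H^2(W_0,W_0-V_0;R)$ whose value on a meridian disk is a unit $\pm g$, $g\in\Gamma_k$. The image of this class in $H^2(W_0,\dd_+;R)$ is zero, because $v$ has coefficients in $J_k$. So it is the coboundary of a class in $H^1(W_0-V_0,\dd_+;R)$. Represent that class by a crossed homomorphism $\delta\colon\cG\to R$. Then $\delta(y)$ is a unit. Also $\delta(\ell)=0$, since $\ell$ comes from $\dd_+$ and $\rho(\ell)=1$. Finally $\delta(\gamma_k\cK)=0$, because $(\delta,\rho)$ maps $\cK$ homomorphically to $R\rtimes Q_k$, and $\gamma_k(R\rtimes Q_k)=1$.

By Lemma~\ref{cobordism}(i) we can write $\ell=az$ with $a\in A$ and $z\in\gamma_k\cK$. It follows that $\delta(a)=0$. The abelianization of $A$ is generated by $y$ as a $\Z[\pi_1W_0]$--module, so $a\equiv\alpha\cdot y$ for some $\alpha\in\Z[\pi_1W_0]$. Then $\rho(\alpha)\delta(y)=\delta(a)=0$, whence $\rho(\alpha)\in I^{k-1}$. Let $I_W$ be the kernel of $\Z[\pi_1W_0]\to\Z\pi$. Since $\ker\rho=\gamma_kK_W\subset1+I_W^k$, we conclude that $\alpha\in I_W^{k-1}$. Thus $\alpha$ is an integral combination of elements $(g_1-1)\cdots(g_{k-1}-1)h$ with $g_i\in K_W$ and $h\in\pi_1W_0$. Each of these takes $y$ to the class of a $k$--fold commutator in $\cK$. Therefore $a$, and with it $\ell$, lies in $[A,A]\cdot\gamma_k\cK$.
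\end{proof}

\begin{thm}\label{remove}
Let $N$ be smooth. Let $L$ be a link with null homotopic components and free nilpotent quotients, and let $f\colon S^2\to N-L$ satisfy \eqref{null}. Then there are maps into $N\times[0,1]$, with pairwise disjoint images, of cylinders $S^2\times[0,1]$ from $L_j\times0$ to $L_j\times1$, and of a $3$--ball which is bounded by $f\times0$ and misses $N\times1$.
\end{thm}

\begin{proof}
If $L$ is empty, then \eqref{null} says that $f$ is null homotopic. Otherwise, after a small homotopy of $f$, Lemmas~\ref{cobordism}, \ref{vzero} and~\ref{caps} provide simply connected complexes $V_0^+,\dots,V_n^+$ with disjoint images in $W$. The sphere $\dd V_0$ is null homologous in $V_0^+$, so it is null homotopic there by the Hurewicz theorem. This gives the ball.

For $j\ge1$, attach $2$--cells to $U_j$ to obtain a simply connected complex $U_j^+$, and extend the inclusion of $U_j$ to a map $U_j^+\to O_j$. Form the abstract union
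\[
Z_j=(U_j^+\times0)\cup_{\Sigma_j\times0}V_j^+\cup_{\Sigma_j\times1}(U_j^+\times1).
\]
It is simply connected because $\Sigma_j$ is connected. The images of $V_0^+,Z_1,\dots,Z_n$ in $W$ are pairwise disjoint, since the $O_j$ are disjoint from each other and from $f$. In $Z_j$ the cycles $L_j\times0$, $\Sigma_j\times0$, $\Sigma_j\times1$ and $L_j\times1$ are homologous. By the Hurewicz theorem the spheres $L_j\times0$ and $L_j\times1$ are homotopic in $Z_j$, which gives the cylinders.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and of {\rm(i)$\Rightarrow$(ii)} in Theorem~\ref{extra}]
We may assume that there are at least two components, so that the link map misses a point of $N$. Deleting this point changes neither $\pi_1N$, nor $\pi_2N$, nor the intersection form of $\wt N$, and it makes $N$ smoothable \cite[8.2]{FQ}. So assume that $N$ is smooth.

Let $f$ be the non-injective component if there is one, and any component otherwise. Let $L$ consist of the others. By Lemmas~\ref{free} and~\ref{deep}, Theorem~\ref{remove} applies. It caps off $f$ and leaves the link $L$ at the top. Repeat this with $L$, and stack the results. All components then bound disjoint singular $3$--balls, and Lemma~\ref{slice} completes the proof.
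\end{proof}

\section{Essential links}\label{sec:essential}

Let $a\colon S^2\to N$ be a map which misses a point $p$, and smooth $N-p$. Choose a standard $3$--ball $B$ in a small smooth $4$--ball disjoint from $a$, and put $U=\dd B$. Take two oppositely oriented copies of $a$. Join them by a tube along an arc which leaves the first copy, travels once around a meridian of $U$, and returns the same way to the second copy. We arrange that the tube meets $B$ transversely in a single small circle. The resulting sphere $f_a$ is disjoint from $U$ and null homotopic in $N$.

If $a$ is a locally flat embedding with trivial normal bundle, we use two parallel copies. Then $U\cup f_a$ is a locally flat link.

\begin{lem}\label{essential}
If $a$ is not null homotopic, then the link map $U\cup f_a$ is not trivial.
\end{lem}

\begin{proof}
By general position a link homotopy can be assumed to miss $p$, and then to be smooth. Let $M$ be the universal cover of $N-p$. Consider transverse maps $b\colon D^3\to M$ and $g\colon S^2\to M$, with $g$ null homologous and disjoint from $b(\dd D^3)$. Then
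\[
Z=\{(x,y)\in D^3\times S^2: b(x)=g(y)\}
\]
is a closed oriented $1$--manifold. Its two projections bound $2$--chains $c_1$ in $D^3$ and $c_2$ in $S^2$. Put
\[
\theta(b,g)=[\,b(c_1)-g(c_2)\,]\in H_2(M)\cong\pi_2N .
\]
This does not depend on the chains, because $H_2(D^3)=0$ and $g$ is null homologous.

A generic homotopy $(b_t,g_t)$ in which $g_t$ stays disjoint from $b_t(\dd D^3)$ gives a cobordism between the two $1$--manifolds. Together with the chains at both ends, its projections form $2$--cycles in $D^3\times[0,1]$ and in $S^2\times[0,1]$. Both cycles are null homologous in $M$, and the difference of their images is the change in $\theta$. So $\theta$ is invariant under such homotopies.

Let $b$ and $g$ be lifts of $B$ and $f_a$ which intersect. Then $Z$ is the circle on the tube. We can take for $c_1$ a small disk, and for $c_2$ the part of $S^2$ on one side of the circle. Thus $\theta(b,g)$ is, up to sign, the class of a lift of $a$, and is nonzero. A link null homotopy of $U\cup f_a$ would lift to $M$ and extend to a homotopy of $b$. At its end $g$ would be constant, and could be moved off the image of $b$. This would give $\theta(b,g)=0$.
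\end{proof}

Lemma~\ref{essential} proves (ii)$\Rightarrow$(i) in Theorem~\ref{extra}.

\begin{proof}[Proof of Theorem~\ref{sharp}]
The definite case is contained in Theorem~\ref{main}. Suppose that the form is indefinite. Being unimodular, it has a primitive class $y$ with $y\cdot y=0$. Put $x=y$ if the form is even and $x=2y$ if it is odd. In both cases $x$ is not characteristic.

Lee and Wilczy\'nski \cite{LW1,LW2}, see also \cite{Co}, proved that a nonzero class $x$ of divisibility $d$ which is not characteristic is represented by a locally flat sphere provided that
\[
b_2(N)\ge\max_{0\le j<d}\Bigl|\operatorname{sign}(N)-\frac{2j(d-j)}{d^2}\,x\cdot x\Bigr| .
\]
This inequality holds because $x\cdot x=0$. The sphere has a normal bundle \cite[9.3]{FQ}, which is trivial since its Euler number is zero. Now apply Lemma~\ref{essential}.
\end{proof}

\begin{rem}
By Lemma~\ref{essential}, the conclusion of Theorem~\ref{main} fails in every $N$ which contains an essential locally flat sphere with trivial normal bundle. If that sphere is smooth, as in $S^2\times S^2$, then so is the counterexample. We do not know whether definiteness of $\wt N$ is necessary for all closed $N$ with nontrivial fundamental group.
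\end{rem}

\begin{rem}
In the proof of Theorem~\ref{main}, definiteness enters only through Lemmas~\ref{free} and~\ref{deep}, so Theorem~\ref{remove} is available in every smooth oriented $4$--manifold. Orientability is used in Lemma~\ref{quadratic}, and the dimension is used in Lemma~\ref{caps} and in the appeal to the Hurewicz theorem. We make no claim about nonorientable manifolds or about wild spheres of higher dimension.
\end{rem}

\end{document}
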